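\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathcal K}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sP}{\mathsf P}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\dv}{\operatorname{div}}

\title{Global Finite-Mass Solutions of the Spherically Symmetric\\ Einstein-Euler Equations for Linear Pressure Laws\\ with Large Initial Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
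We study the Cauchy problem for the spherically symmetric Einstein-Euler equations with pressure $p=\sigma^2\rho$, $0<\sigma<1$, which includes the radiation fluid. For all initial data of finite ADM mass with $2m<r$, we construct a weak entropy solution for all Schwarzschild time and all $r>0$. The data may be large, unbounded, and of unbounded variation, and may contain vacuum. No ball about the centre is removed. The solution satisfies all the Einstein equations and the second law of thermodynamics, conserves the ADM mass, and exchanges neither mass nor momentum with the centre. The proof uses a family of special entropy pairs that joins the two null components of the energy-momentum. This family gives higher integrability of the density and a compensated compactness framework based on equi-integrability. Its endpoint limits show that no mass is lost to thin shells or to matter moving at the speed of light.
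\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The subject of this paper is the global existence of weak solutions of the Einstein-Euler equations (EEEs)
\begin{equation}\label{EE}
\mathrm{Ric}_{ab}-\tfrac12\,\mathrm{Scal}\;\mathbf g_{ab}=8\pi\big((\rho+p)u_au_b+p\,\mathbf g_{ab}\big).
\end{equation}
They govern a self-gravitating perfect fluid in general relativity. Here $\mathbf g$ is the spacetime metric, $\rho\ge0$ the energy density, $p$ the pressure, and $u$ the unit four-velocity. We take the linear pressure law
\begin{equation}\label{eos}
p=\sigma^2\rho,\qquad 0<\sigma<1,
\end{equation}
a standard model in the study of gravitational collapse. The radiation fluid has $\sigma^2=\frac13$.

For spherically symmetric solutions we use Schwarzschild coordinates $(t,r)\in\R_+^2:=(0,\infty)^2$:
\[
\mathbf g=-e^{2\mu}\mathrm dt^2+e^{2\lambda}\mathrm dr^2+r^2\mathbf g_{\mathbb S^2},\qquad
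u=\frac{e^{-\mu}\partial_t+v\,e^{-\lambda}\partial_r}{\sqrt{1-v^2}},\qquad |v|<1.
\]
In terms of
\begin{equation}\label{EJS}
E=4\pi r^2\frac{\rho+pv^2}{1-v^2},\qquad J=4\pi r^2\frac{(\rho+p)v}{1-v^2},\qquad S=4\pi r^2\frac{\rho v^2+p}{1-v^2},
\end{equation}
system \eqref{EE} becomes (cf.\ \cite{GT,RRS})
\begin{equation}\label{ES}
\left\{\begin{aligned}
&e^{-2\lambda}(2r\lambda_r-1)+1=2E,\\
&e^{-2\lambda}(2r\mu_r+1)-1=2S,\\
&r\lambda_t=-e^{\mu+\lambda}J,\\
&(e^{\mu-\lambda}\mu_r)_r-(e^{\lambda-\mu}\lambda_t)_t+\tfrac1r(e^{\mu-\lambda})_r=8\pi p\,e^{\mu+\lambda}.
\end{aligned}\right.
\end{equation}
The mass inside radius $r$ is $m=\frac r2(1-e^{-2\lambda})$. We prescribe
\begin{equation}\label{IC}
(\rho,v)|_{t=0}=(\rho_0,v_0),\qquad m|_{r=0}=0,\qquad \mu\to0\ \text{ as } r\to\infty.
\end{equation}

Classical solutions cannot be expected to be global for large data. Relativistic fluids form shocks \cite{Ch07}, and smooth collapsing solutions of \eqref{EE}--\eqref{eos} with small $\sigma$ can form naked singularities at the centre, as predicted by Ori-Piran \cite{OP} and proved by Guo-Had\v zi\'c-Jang \cite{GHJ}. One therefore asks whether the evolution continues for all time in a weak sense. For a self-gravitating scalar field, Christodoulou \cite{Ch86} constructed global generalized solutions with large spherically symmetric data. To our knowledge, the corresponding problem for a fluid with pressure has remained open.

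The closest results both concern the law \eqref{eos} and use the Glimm scheme. Groah-Temple \cite{GT} constructed shock wave solutions of \eqref{ES} locally in time and away from the centre, for data of locally bounded variation. Burtscher-LeFloch \cite{BL} worked in Eddington-Finkelstein coordinates. For a class of data of bounded variation, they obtained solutions that last long enough to form a trapped surface.

More is known on fixed backgrounds and for symmetries without a centre. Planar flows in Minkowski space were treated by Smoller-Temple \cite{ST} in $BV$, and by LeFloch-Yamazaki \cite{LY} and Chen-Schrecker \cite{CS} in $L^\infty$; see \cite{LX} for a Schwarzschild background. For Gowdy symmetry we refer to LeFloch-Rendall \cite{LR}. Le Floch-LeFloch \cite{LL1,LL2,LL3} have recently developed a finite-energy theory for torus symmetry, which uses the div-curl structure of the equations and entropy currents for general pressure laws.

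In Newtonian gravity, global spherically symmetric solutions that include the origin were obtained by Chen-He-Wang-Yuan \cite{CHWY} for polytropic gases and by Chen-Huang-Li-Wang-Wang \cite{CHLWW} for general pressure laws, building on \cite{LW,CP}. Our strategy comes from \cite{CHLWW}. There, a special entropy is designed to connect two physical ones (the energy and its negative), and its source is controlled by higher integrability of the density on an unbounded domain. The entropy dissipation is not known to be compact in $H^{-1}$, and equi-integrability is used in the div-curl lemma to make up for this.

We adapt that strategy to prove that \eqref{ES}--\eqref{IC} has a global entropy solution for all data of finite mass with $2m<r$ (Theorem \ref{main}). The argument has three stages:
\begin{itemize}
\item construct solutions of a truncated system, with bounds independent of the truncation;
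\item prove their compactness wherever the density does not tend to zero;
\item show that the remaining region carries no mass in the limit.
\end{itemize}
Each stage meets a difficulty that is absent from the Newtonian problem.

(i) The metric may degenerate, and the entropy balance laws contain superlinear sources. We bound the metric on each set $[0,T]\times[d,\infty)$ by means of an integral identity for $e^{\mu+\lambda}$. Identities and bounds of this kind are familiar for the Einstein-Vlasov system \cite{RRS,An}. We absorb the superlinear sources by weighting the entropies with primitives of $E\pm J$, in the spirit of Glimm's interaction potential.

(ii) The entropy pairs are not known to be bounded in $L^2$, so the div-curl lemma of Conti-Dolzmann-M\"uller \cite{CDM} used in \cite{CHLWW} does not apply. We prove a version for vector fields with nonnegative time component. The resulting Young measure may have unbounded support. We reduce it by analytic continuation in the entropy parameter, an idea of Huang-Wang \cite{HW} for bounded isothermal flows. The commutation relation itself cannot be continued far enough with the available moments, so we continue a Pl\"ucker identity derived from it. A related cyclic identity appears in \cite{LPS}.

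(iii) The mass bounds $E$ only in $L^1$. Mass could thus concentrate on shells, or survive with $\rho\to0$ and $|v|\to1$ as null dust. Our special entropies $\eta_s$, $\gamma^{-1}<s<\gamma$, are concave and sublinear, and they vanish on null dust. On fluid states, they tend to multiples of $E\mp J$ at the two ends of this interval. Their entropy inequalities show that the mass of the fluid part of the limit cannot decrease. Since the total mass is conserved, there is no other part.

In \S2 we state the main theorems. The metric is studied in \S3 and the entropy pairs in \S4. The truncated system is solved in \S5, and its solutions are estimated in \S6. The compactness framework is proved in \S7, independently of \S\S5--6, and the main theorem in \S8. Appendix A contains the div-curl lemma.

\smallskip\noindent{\bf Notations.} We write $\iint$ for integration in $(t,r)$, and $\ba\wedge\bb=a^0b^1-a^1b^0$ and $\dv\ba=\partial_ta^0+\partial_ra^1$ for planar fields. The subscript ``$\loc$'' refers to the sets $[0,T]\times K$ with $T>0$ and $K\Subset\R_+$. Constants may always depend on $\sigma$.

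\section{Mathematical Problem and Main Theorems}

Let $\rho_0\ge0$ and $v_0\in(-1,1)$ be measurable, and define $E_0,J_0$ by \eqref{EJS}. Our only assumptions are
\begin{equation}\label{data}
M:=\int_0^\infty E_0\dd r<\infty,\qquad A_0(r):=1-\frac2r\int_0^rE_0\dd y>0\quad\text{for }r>0.
\end{equation}
The number $M$ is the ADM mass. The second condition is necessary, since $A_0=e^{-2\lambda}|_{t=0}$. We set
\begin{equation}\label{Abar}
\underline A(t,r):=\exp\Big(-\sup_{y\ge r}\frac1{A_0(y)}-\frac{2t}r\Big)>0.
\end{equation}

Introduce the constants
\[
\gamma=\frac{1+\sigma}{1-\sigma},\qquad \kappa=\frac{1-\sigma^2}{1+\sigma^2}=\frac{2\gamma}{\gamma^2+1},\qquad
\kappa'=\frac{1-\kappa}\kappa=\frac{(\gamma-1)^2}{2\gamma},\qquad \vartheta=\frac1{\kappa^2}-1,
\]
and the variables $f,g,Z\ge0$ given by
\[
f^2=2\pi r^2(\rho+p)\frac{1+v}{1-v},\qquad g^2=2\pi r^2(\rho+p)\frac{1-v}{1+v},\qquad Z=\kappa fg=2\pi r^2(\rho-p).
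\]
The conserved variables and their fluxes are
\begin{equation}\label{UF}
U:=(E+J,\,E-J)=(f^2+Z,\,Z+g^2),\qquad F:=(J+S,\,J-S)=(f^2-Z,\,Z-g^2).
\end{equation}
We have
\begin{equation}\label{alg}
S=E-2Z\ge0,\qquad ES-J^2=\vartheta Z^2,\qquad 4\pi r^2p=\kappa'Z.
\end{equation}
By Lemma \ref{homeo} below, $f,g,Z,F$ are continuous functions of $U\in[0,\infty)^2$. The fluid states, including vacuum, form the set
\[
\K:=(0,\infty)^2\cup\{0\}.
\]
The other points of the closed quadrant represent null dust.

We now write the evolution equations together with their truncations. For an integer $n\ge4$, let $I_n=[\frac1n,n]$. Fix a smooth $\chi:I_n\to[0,1]$ that vanishes exactly at the two endpoints and equals $1$ on $[\frac2n,\frac n2]$. Put $\tilde Z=\min\{Z,n\}$, and extend $U$ and $\chi$ by zero outside $I_n$. For $n=\infty$, put $I_n=\R_+$, $\chi=1$, and $\tilde Z=Z$. In all cases define
\begin{gather}
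m=\int_0^rE\dd y,\qquad A=1-\frac{2m}r,\qquad b=\exp\Big(-\int_r^\infty\frac{2(E-\tilde Z)}{yA}\dd y\Big),\qquad c=bA,\label{met}\\
\Gamma=\frac{2b}r\Big(\kappa'A-\frac mr-\vartheta\tilde Z\Big),\qquad \Sigma=\Gamma Z,\label{Gam}
\end{gather}
and consider
\begin{equation}\label{sys}
U_t+(\chi cF)_r=\chi\Sigma\,(1,-1).
\end{equation}
For $n=\infty$ and smooth solutions, this is equivalent to \eqref{ES}, with
\begin{equation}\label{lm}
A=e^{-2\lambda},\qquad b=e^{\mu+\lambda},\qquad c=e^{\mu-\lambda}.
\end{equation}

Next we define the special entropy pairs $(\eta_s,q_s)$. For $s>0$, let
\begin{gather}
\alpha=\frac{\gamma s-(\gamma s)^{-1}}{\gamma^2-\gamma^{-2}},\qquad
\beta=\frac{\gamma s^{-1}-\gamma^{-1}s}{\gamma^2-\gamma^{-2}},\qquad h=\frac{1+\alpha+\beta}2,\qquad e_s=f^\alpha g^\beta,\label{ab}\\
P_s=(\gamma s+1)fe_s,\qquad Q_s=(s+\gamma)ge_s,\qquad \eta_s=P_s+Q_s,\qquad q_s=P_s-Q_s.\label{PQ}
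\end{gather}
The corresponding source is
\begin{equation}\label{G}
G_s=(1-h)(\chi c)_r\,q_s+\chi\Gamma(\alpha Q_s-\beta P_s).
\end{equation}
Since $(\alpha,\beta)=(1,0)$ at $s=\gamma$ and $(\alpha,\beta)=(0,1)$ at $s=\gamma^{-1}$,
\begin{equation}\label{ends}
(\eta_\gamma,q_\gamma,G_\gamma)=(\gamma^2+1)(U_1,F_1,\chi\Sigma),\qquad
(\eta_{1/\gamma},q_{1/\gamma},G_{1/\gamma})=(\gamma+\gamma^{-1})(U_2,F_2,-\chi\Sigma).
\end{equation}
The entropy inequalities with initial data $U_0$ are
\begin{equation}\label{ent}
\iint\big(\eta_s\varphi_t+\chi cq_s\varphi_r+G_s\varphi\big)+\int\eta_s(U_0)\varphi(0,r)\dd r\le0
\qquad\text{for } 0\le\varphi\in C_c^1([0,\infty)\times I_n).
\end{equation}
Equality for $s=\gamma^{\pm1}$ is the weak form of \eqref{sys}. For finite $n$, the test functions need not vanish at the endpoints of $I_n$.

\begin{theorem}[Global solutions of the truncated system]\label{trunc}
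Let $n<\infty$, and let $U_0:I_n\to(0,\infty)^2$ be Lipschitz and satisfy \eqref{data}. Then there is a $\K$-valued function $U$, belonging to $L^\infty(0,T;L^\ell(I_n))$ for all $T,\ell<\infty$, that satisfies \eqref{ent} for every $s\in[\gamma^{-1},\gamma]$, with equality for $s=\gamma^{\pm1}$. Moreover, for a.e.\ $t>0$ and all $r>0$,
\begin{equation}\label{bounds}
\int_0^\infty E\dd r=M,\qquad \int_0^\infty\frac{bE}{rA}\dd r\le1,\qquad
\underline A\le A\le1,\qquad e^{-2M/(r\underline A)}\le b\le1.
\end{equation}
\end{theorem}

For the full equations we use the following notion of solution.

\begin{definition}\label{def}
A measurable function $(\rho,v,\lambda,\mu)$ on $\R_+^2$ is a global finite-mass entropy solution of \eqref{ES}--\eqref{IC} if the following hold.
\begin{enumerate}
\item[(i)] $\rho\ge0$ and $|v|<1$ a.e., and $\int_0^\infty E\dd r=M$ for a.e.\ $t$. The functions $\lambda,\mu$ are given by \eqref{met} and \eqref{lm} with $n=\infty$, and are bounded on $[0,T]\times[d,\infty)$ for all $T,d>0$.
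\item[(ii)] $\lambda_t,\lambda_r,\mu_r\in L^1_\loc$. The first three equations in \eqref{ES} hold a.e., and the fourth holds in $\mathcal D'(\R_+^2)$.
\item[(iii)] $\Sigma\in L^1((0,T)\times\R_+)$ for all $T$. For every $\varphi\in C^1_c([0,\infty)^2)$, not necessarily zero at $r=0$,
\begin{equation}\label{weak}
\iint\big(U\varphi_t+cF\varphi_r+\Sigma\,(1,-1)\,\varphi\big)+\int_0^\infty U_0\,\varphi(0,r)\dd r=0.
\end{equation}
\item[(iv)] The second law $\nabla_a(\rho^{1/(1+\sigma^2)}u^a)\ge0$ holds, that is,
\begin{equation}\label{second}
\partial_t\Big(\frac{r^2e^\lambda\rho^{1/(1+\sigma^2)}}{\sqrt{1-v^2}}\Big)+\partial_r\Big(\frac{r^2e^\mu\rho^{1/(1+\sigma^2)}v}{\sqrt{1-v^2}}\Big)\ge0\qquad\text{in }\mathcal D'(\R_+^2).
\end{equation}
\end{enumerate}
\end{definition}

The next theorem is used twice: to prove Theorem \ref{trunc}, and to let $n\to\infty$.

\begin{theorem}[Compensated compactness framework]\label{cc}
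Let $\Omega\subset\R^2$ be a bounded open rectangle and $U^j\in L^2(\Omega;[0,\infty)^2)$. Let $0<c_*\le c^j\le1$, with $\partial_rc^j$ bounded in $L^1(\Omega)$. Assume:
\begin{enumerate}
\item[\rm(i)] $E(U^j)+Z(U^j)^2$ is bounded in $L^1(\Omega)$.
\item[\rm(ii)] For each $s$ near $1$, there are fields $\ba_s^j\in L^2(\Omega;\R^2)$ with nonnegative first component, whose divergences are bounded in the space of finite measures on $\Omega$, and such that
\[
(1+\|U^j\|_{L^2})\,\big\|\ba^j_s-(\eta_s(U^j),c^jq_s(U^j))\big\|_{L^2}\to0.
\]
\end{enumerate}
Then there are a subsequence and a measurable $U:\Omega\to\K$ such that $U^j\to U$ a.e.\ on $\{U\ne0\}$, and $\Phi(U^j)\to\Phi(U)$ in measure on $\Omega$ for every $\Phi\in C([0,\infty)^2)$ that vanishes on the two axes.
\end{theorem}

Our main result is the following.

\begin{theorem}[Global existence of finite-mass solutions]\label{main}
Let $0<\sigma<1$, and let $(\rho_0,v_0)$ satisfy \eqref{data}. Then \eqref{ES}--\eqref{IC} has a global finite-mass entropy solution. It satisfies \eqref{bounds}, the inequalities \eqref{ent} with $n=\infty$ for all $s\in[\gamma^{-1},\gamma]$, and
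\begin{equation}\label{rho2}
\int_0^T\!\!\int_0^\infty e^{\mu+\lambda}\rho^2\,r^3\dd r\dd t\le C(\sigma)(M+T)\qquad\text{for all }T>0.
\end{equation}
In addition, $m$ and $\lambda$ are continuous on $[0,\infty)\times\R_+$.
\end{theorem}

\begin{remark}
The initial ratio $2m/r$ may be arbitrarily close to $1$. The continuity of $m$ means that no thin shell forms at any time. Since $m<r/2$ and \eqref{weak} has no boundary term, the centre carries no mass and exerts no force.
\end{remark}

\begin{remark}
The solution is global in the time $t$ of an observer at infinity. Schwarzschild coordinates do not enter a trapped region, so the theorem does not describe the interior of a black hole. We do not assert regularity of the metric at $r=0$ (compare \cite{GHJ}), nor uniqueness.
\end{remark}

\section{Properties of the Conserved Variables and the Metric}

We first check that \eqref{UF} is a change of variables up to the boundary.

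\begin{lemma}\label{homeo}
The map $(f,g)\mapsto U$ is a homeomorphism of $[0,\infty)^2$ and a diffeomorphism of $(0,\infty)^2$. The functions $Z(U)$ and
\[
\mathcal V(U):=(f^2,Z),\qquad \mathcal W(U):=(Z,g^2)
\]
are globally Lipschitz, and $U=\mathcal V+\mathcal W$, $F=\mathcal V-\mathcal W$.
\end{lemma}

\begin{proof}
By monotonicity, the equation $Z^2=\kappa^2(U_1-Z)(U_2-Z)$ has a unique root in $[0,\min\{U_1,U_2\}]$. It is continuous in $U$, and positive exactly when $U_1U_2>0$. It determines $f^2=U_1-Z$ and $g^2=U_2-Z$. In the open quadrant, the implicit function theorem gives
\[
\nabla_UZ=\frac{\kappa^2(g^2,f^2)}{2Z+\kappa^2(f^2+g^2)}\in[0,1]^2.\qedhere
\]
\end{proof}

Differentiating \eqref{met}, we find
\begin{equation}\label{cr}
c_r=\frac{2b}r\Big(\frac mr-\tilde Z\Big),\qquad \ln c=-\int_r^\infty\frac2{yA}\Big(\frac my-\tilde Z\Big)\dd y.
\end{equation}

\begin{lemma}[Bounds on the metric]\label{metric}
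Let $U$ take values in $[0,\infty)^2$, with $\int_0^\infty E\dd r=M$ and $A>0$ for $0\le t\le T$. Suppose that $m$ is Lipschitz, $A|_{t=0}=A_0$, and $|m_t|\le cE$ a.e. Then \eqref{bounds} holds on $[0,T]$.
\end{lemma}

\begin{proof}
Since $0\le2\tilde Z\le E$, we have $0<b\le1$ and $b_r\ge bE/(rA)$. Integration gives the second bound in \eqref{bounds}. Next,
\[
|(A^{-1})_t|=\frac{2|m_t|}{rA^2}\le\frac{2bE}{rA},\qquad\text{so that}\qquad
\int_r^{2r}\frac{\mathrm dy}{A(t,y)}\le\int_r^{2r}\frac{\mathrm dy}{A_0(y)}+2t.
\]
As $m$ is nondecreasing in $r$, we have $yA(t,y)\le y-r+rA(t,r)$ for $y\ge r$. Hence
\[
\int_r^{2r}\frac{\mathrm dy}{A(t,y)}\ge\int_r^{2r}\frac{r\dd y}{y-r+rA(t,r)}\ge r\ln\frac1{A(t,r)}.
\]
This proves $A\ge\underline A$. The lower bound for $b$ follows from \eqref{met}, since $\underline A$ is nondecreasing in $r$.
\end{proof}

\begin{lemma}[Recovery of the Einstein equations]\label{einstein}
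Let $n=\infty$. Suppose that Definition \ref{def}{\rm(i)} holds and that $m_t=-cJ$. Then $\lambda_t,\lambda_r,\mu_r\in L^1_\loc$, and the first three equations in \eqref{ES} hold a.e. With $R:=rA$, the fourth is equivalent to
\begin{equation}\label{ang}
\Big(\frac JR\Big)_t+\Big(\frac{cS}R\Big)_r=\frac c{R^2}\Big(2\kappa'AZ-\frac{2m}rZ-S\Big)\qquad\text{in }\mathcal D'(\R_+^2).
\end{equation}
\end{lemma}

\begin{proof}
We have $m\in W^{1,1}_\loc$, and the chain rule gives
\begin{equation}\label{der}
\lambda_r=\frac{E-m/r}R,\qquad \mu_r=\frac{S+m/r}R,\qquad \lambda_t=-\frac{cJ}R.
\end{equation}
These are the first three equations. The left side of the fourth is therefore the left side of \eqref{ang} plus $(cm/(rR))_r+c_r/r$. Use \eqref{cr}, $R_r=1-2E$, and $2m/(rR)=R^{-1}-r^{-1}$ to obtain
\[
\Big(\frac{cm}{rR}\Big)_r+\frac{c_r}r=\frac c{R^2}\Big(\big(\tfrac mr-Z\big)(1+A)+E-\frac{1-A^2}2\Big)=\frac c{R^2}\Big(S+\frac{2m}rZ\Big).
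\]
Finally, $8\pi pb=2\kappa'AZc/R^2$ by \eqref{alg}.
\end{proof}

\section{Entropy Analysis: Special Entropy Pairs}

\subsection{Splitting along the null directions}

From \eqref{ab},
\[
k:=\alpha-\beta=\frac{s-s^{-1}}{\gamma-\gamma^{-1}},\qquad 2h-1=\frac{s+s^{-1}}{\gamma+\gamma^{-1}}.
\]
For $V,W\in(0,\infty)^2$ define
\[
\sP_s(V)=(\gamma s+1)V_1^{\frac{1+k}2}\Big(\frac{V_2}\kappa\Big)^\beta,\qquad
\sQ_s(W)=(s+\gamma)\Big(\frac{W_1}\kappa\Big)^\alpha W_2^{\frac{1-k}2}.
\]
Both functions are homogeneous of degree $h$, and $P_s=\sP_s(\mathcal V(U))$, $Q_s=\sQ_s(\mathcal W(U))$.

For $s\in[\gamma^{-1},\gamma]$, all four exponents are nonnegative and $h\le1$. The functions then extend continuously to the closed quadrant, and
\begin{equation}\label{growth}
|q_s|\le\eta_s\le CE^h\le C(1+E)
\end{equation}
uniformly in $s$. For $s\in(\gamma^{-1},\gamma)$, we have $h<1$, and $P_s,Q_s$ vanish on the axes. For $s\notin[\gamma^{-1},\gamma]$, we have $h>1$, and each of $\sP_s,\sQ_s$ has one negative exponent.

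\begin{lemma}\label{split}
The following statements hold.
\begin{enumerate}
\item[\rm(i)] $\nabla\sP_s(\mathcal V(U))=\nabla\sQ_s(\mathcal W(U))=\nabla\eta_s(U)$ and $\nabla q_s=\nabla\eta_s\nabla F$ for $U\in(0,\infty)^2$.
\item[\rm(ii)] For $s\in[\gamma^{-1},\gamma]$, the functions $\sP_s,\sQ_s$ are concave, and
\[
\Delta_s(V,W):=\eta_s(V+W)-\sP_s(V)-\sQ_s(W)\ge0.
\]
For all other $s>0$, they are convex, and $\Delta_s\le0$.
\item[\rm(iii)] On $\K\times\K$, the function $\Delta_1$ vanishes only if $V=\mathcal V(V+W)$.
\item[\rm(iv)] For $s>\gamma$, let $H_s=(\sP_s+\sP_{1/s})(V)+(\sQ_s+\sQ_{1/s})(W)$. Then $|(V,W)|^{h}\le C_sH_s$, and the closure of each set $\{H_s\le L\}$ is a compact subset of $\K\times\K$.
\item[\rm(v)] Let $s_*\in\{\gamma^{-1},\gamma\}$. As $s\to s_*$ within $(\gamma^{-1},\gamma)$, we have $(\eta_s,q_s)\to(\eta_{s_*},q_{s_*})$ pointwise on $\K$, and $(\eta_s-\eta_{s_*})_+\le o(1)(1+E)$ uniformly.
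\end{enumerate}
\end{lemma}

\begin{proof}
(i) We have
\[
1+k=\frac{(s+\gamma)(\gamma s-1)}{s(\gamma^2-1)},\qquad \frac{2\alpha}\kappa=\frac{(\gamma s+1)(\gamma s-1)}{s(\gamma^2-1)}.
\]
Thus $\kappa(1+k)(\gamma s+1)=2\alpha(s+\gamma)$. Replacing $s$ by $1/s$ gives $\kappa(1-k)(s+\gamma)=2\beta(\gamma s+1)$. These two identities say that
\[
\Big(\frac{(1+k)P_s}{2f^2},\frac{\beta P_s}Z\Big)=\Big(\frac{\alpha Q_s}Z,\frac{(1-k)Q_s}{2g^2}\Big),
\]
which is the equality of the two gradients. The rest follows from $\mathrm d\mathcal V+\mathrm d\mathcal W=\mathrm dU$ and $\mathrm d\mathcal V-\mathrm d\mathcal W=\mathrm dF$.

(ii) The Hessian of $x^ay^{a'}$ has diagonal entries with the signs of $a(a-1)$ and $a'(a'-1)$, and determinant with the sign of $aa'(1-a-a')$. This gives the concavity and convexity. Now compare $\sP_s$ and $\sQ_s$ with their tangent planes at $\mathcal V(U)$ and $\mathcal W(U)$, where $U=V+W$. The linear terms cancel by (i), which gives the sign of $\Delta_s$.

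(iii) If $U=V+W=0$, the claim is trivial. Otherwise $U\in(0,\infty)^2$. The function $\sP_1$ is concave on the closed quadrant and strictly concave in the open one. It therefore meets its tangent plane at $\mathcal V(U)$ only at that point.

(iv) The negative exponent falls on $V_2$ in $\sP_s$, and on $V_1$ in $\sP_{1/s}$. Their sum is thus positive, homogeneous of degree $h(s)=h(1/s)$, and tends to infinity at every nonzero point of the axes. The same holds for $\sQ_s+\sQ_{1/s}$.

(v) The pointwise convergence is clear from \eqref{PQ}. By the weighted arithmetic-geometric mean inequality,
\[
\eta_s\le(\gamma s+1)\Big(\frac{1+k}2f^2+\frac\beta\kappa Z+1-h\Big)+(s+\gamma)\Big(\frac\alpha\kappa Z+\frac{1-k}2g^2+1-h\Big).
\]
The coefficients on the right are continuous in $s$, and equality holds for $s=s_*$.
\end{proof}

\subsection{Interaction with the conserved currents}

The next lemma shows that two determinants dominate the superlinear part of $G_s$.

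\begin{lemma}\label{inter}
With $\gamma'=\gamma-\gamma^{-1}$,
\begin{equation}\label{dets}
\eta_sF_1-q_sU_1=\gamma'(\gamma-s)Zfe_s,\qquad q_sU_2-\eta_sF_2=\gamma'(\gamma s-1)Zge_s.
\end{equation}
On an interval where $\chi=1$,
\begin{equation}\label{Gs}
G_s=\frac{2b}r\Big(L_s+\tilde Z\,\frac{(\gamma-s)^2P_s-(\gamma s-1)^2Q_s}{4\gamma s}\Big),
\end{equation}
where $L_s=(1-h)\frac mrq_s+(\kappa'A-\frac mr)(\alpha Q_s-\beta P_s)$. In particular,
\begin{equation}\label{G1}
G_1=\frac br\Big(\frac mr-(1-\kappa)A+\kappa'\tilde Z\Big)q_1,\qquad Eq_1-J\eta_1=-\kappa'Zq_1.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{UF}, the left sides in \eqref{dets} are $2(Q_sf^2-P_sZ)$ and $2(P_sg^2-Q_sZ)$. Insert \eqref{PQ} and $fg=(\gamma^2+1)Z/(2\gamma)$. Formula \eqref{Gs} follows from \eqref{Gam}, \eqref{G}, \eqref{cr}, and the identities
\[
\vartheta\beta-(1-h)=\frac{(\gamma-s)^2}{4\gamma s},\qquad \vartheta\alpha-(1-h)=\frac{(\gamma s-1)^2}{4\gamma s}.
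\]
For $s=1$ we have $\alpha=\beta=\kappa/2$, which gives the first formula in \eqref{G1}. The second is half the difference of the two identities \eqref{dets}.
\end{proof}

\section{Existence of Global Solutions of the Truncated System}

In this section we prove Theorem \ref{trunc}. We use a two-velocity relaxation approximation of Jin-Xin type \cite{JX}, with $\sP_s$ and $\sQ_s$ as kinetic entropies in the manner of Bouchut \cite{Bo} and Serre \cite{Se}. For $\eps>0$, consider on $I_n$
\begin{equation}\label{relax}
\left\{\begin{aligned}
&V_t+(\chi cV)_r=\eps^{-1}(\mathcal V(U)-V)-\chi\Gamma\zeta\,(0,1),\\
&W_t-(\chi cW)_r=\eps^{-1}(\mathcal W(U)-W)+\chi\Gamma\zeta\,(1,0),\\
&(V,W)|_{t=0}=(\mathcal V(U_0),\mathcal W(U_0)).
\end{aligned}\right.
\end{equation}
Here $U=V+W$, $\zeta=\min\{V_2,W_1\}$, and $c,\Gamma$ are computed from $U$ by \eqref{met}--\eqref{Gam}. No boundary condition is needed, because $\chi=0$ on $\partial I_n$. Constants in this section may depend on $n,T,s,U_0$, but not on $\eps$ unless indicated. The proof has four steps.

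\smallskip
1. \emph{Global solvability of \eqref{relax}.} Consider continuous $(V,W)$ on $I_n$ with positive components and $A>0$. By \eqref{Gam} and \eqref{cr},
\begin{equation}\label{coef}
|\Gamma|+|(\chi c)_r|\le C.
\end{equation}
On this set, $\chi c$, $(\chi c)_r$, and the right sides of \eqref{relax} are locally Lipschitz functions of $(V,W)$ in the supremum norm, by Lemma \ref{homeo}. Their Lipschitz constants in $r$ are at most $C'(1+\mathrm{Lip}(V,W))$, where $C'$ depends only on $n$, $\eps$, $\sup|(V,W)|$, and $\sup A^{-1}$.

The usual iteration along characteristics is therefore bounded in the Lipschitz norm and contractive in the supremum norm for a short time. It gives a local Lipschitz solution. By Gr\"onwall's inequality for $\mathrm{Lip}(V,W)$, this solution continues as long as $A^{-1}$, the components of $(V,W)$, and their reciprocals stay bounded.

By \eqref{coef} and the definition of $\zeta$, each component $y$ satisfies $-C_\eps y\le\dot y\le C_\eps|(V,W)|$ along its characteristics. This bounds the components above and below on finite time intervals. Adding the four equations gives
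\[
E_t+(\chi c\hat J)_r=0,\qquad \hat J:=\tfrac12(V_1+V_2-W_1-W_2),\qquad |\hat J|\le E.
\]
Hence the mass is conserved and $|m_t|\le cE$. Lemma \ref{metric} yields \eqref{bounds}, so the solution $(V^\eps,W^\eps)$ is global.

\smallskip
2. \emph{Entropy estimates.} Write $\sP_s=\sP_s(V^\eps)$ and $\sQ_s=\sQ_s(W^\eps)$. The chain rule and Euler's identity for homogeneous functions give
\begin{equation}\label{kin}
(\sP_s+\sQ_s)_t+\big(\chi c(\sP_s-\sQ_s)\big)_r=D_s^\eps+G_s^\eps,
\end{equation}
where
\begin{align*}
D_s^\eps&=\eps^{-1}\big(\nabla\sP_s\cdot(\mathcal V(U^\eps)-V^\eps)+\nabla\sQ_s\cdot(\mathcal W(U^\eps)-W^\eps)\big),\\
G_s^\eps&=(1-h)(\chi c)_r(\sP_s-\sQ_s)+\chi\Gamma\Big(\alpha\frac\zeta{W^\eps_1}\sQ_s-\beta\frac\zeta{V^\eps_2}\sP_s\Big).
\end{align*}
By \eqref{coef}, $|G_s^\eps|\le C(\sP_s+\sQ_s)$. By Lemma \ref{split}(ii), $\eps D_s^\eps\ge\Delta_s\ge0$ for $s\in[\gamma^{-1},\gamma]$, and $\eps D_s^\eps\le\Delta_s\le0$ otherwise. For $s=\gamma^{\pm1}$, the two gradients are the same constant vector, so $D_s^\eps=0$.

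For $s>\gamma$, add \eqref{kin} for $s$ and $1/s$, and integrate over $I_n$. Gr\"onwall's inequality gives
\begin{equation}\label{H}
\sup_{t\le T}\int_{I_n}H_s(V^\eps,W^\eps)\dd r\le C.
\end{equation}
Since $h\to\infty$ as $s\to\infty$, the family $(V^\eps,W^\eps)$ is bounded in $L^\infty(0,T;L^\ell(I_n))$ for every $\ell<\infty$. For $s\in[\gamma^{-1},\gamma]$, integration of \eqref{kin} then gives
\begin{equation}\label{D}
\int_0^T\!\!\int_{I_n}D_s^\eps\le C,\qquad\text{and hence}\qquad \int_0^T\!\!\int_{I_n}\Delta_1(V^\eps,W^\eps)\le C\eps.
\end{equation}

\smallskip
3. \emph{Strong convergence.} Use \eqref{H} for one fixed $s>\gamma$, together with Lemma \ref{split}(iv). For each $L$, the values $(V^\eps,W^\eps)$ lie in a fixed compact subset of $\K\times\K$, except on a subset of $(0,T)\times I_n$ of measure at most $C/L$. Then \eqref{D} and Lemma \ref{split}(iii) imply
\[
V^\eps-\mathcal V(U^\eps)=\mathcal W(U^\eps)-W^\eps\to0
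\]
in measure, and thus in every $L^\ell((0,T)\times I_n)$ with $\ell<\infty$.

Consequently, Theorem \ref{cc} applies on each rectangle compactly contained in $\R_+\times\operatorname{int}I_n$. We take $\chi c^\eps$ for $c^j$, and for $\ba_s^j$ the field whose divergence appears in \eqref{kin}. A diagonal argument gives a $\K$-valued function $U$ such that, along a subsequence, $U^\eps\to U$ a.e.\ on $\{U\neq0\}$ and $Z(U^\eps)\to Z(U)$ in measure.

On a compact subset of $\K$, the function $Z$ vanishes only at $0$. Hence $U^\eps\to0$ in measure on $\{U=0\}$. We conclude that
\[
(V^\eps,W^\eps)\to(\mathcal V(U),\mathcal W(U))\qquad\text{in }L^\ell((0,T)\times I_n)\text{ for all }T,\ell<\infty.
\]

\smallskip
4. \emph{Passage to the limit.} By Step 3 and \eqref{bounds}, the bounded coefficients $m,A,b,c,c_r,\Gamma$ converge in measure to those generated by $U$, and \eqref{bounds} holds for $U$. For $s\in[\gamma^{-1},\gamma]$, the functions $\alpha\zeta\sQ_s/W_1$ and $\beta\zeta\sP_s/V_2$ extend continuously to $[0,\infty)^4$ and grow at most linearly. At $(\mathcal V(U),\mathcal W(U))$ they equal $\alpha Q_s$ and $\beta P_s$. Thus $G_s^\eps\to G_s$ in $L^1((0,T)\times I_n)$. Testing \eqref{kin} with $\varphi$ and letting $\eps\to0$ proves Theorem \ref{trunc}.\hfill$\square$

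\section{Uniform Estimates of Approximate Solutions}

Let $U_0$ correspond to the data of Theorem \ref{main}. The number $d_n:=\inf_{r\ge1/n}rA_0(r)$ is positive. Choose a Lipschitz function $U_0^n:I_n\to(0,\infty)^2$ with $\|U_0^n-U_0\|_{L^1(I_n)}\le\min\{1/n,d_n/4\}$, and extend it by zero. Then
\begin{equation}\label{datan}
U_0^n\to U_0\ \text{ in }L^1(\R_+),\qquad M^n\to M,\qquad A_0^n\ge\tfrac12A_0,
\end{equation}
and $A_0^n\to A_0$ uniformly on $[d,\infty)$ for each $d>0$.

Let $U^n$ be the solution given by Theorem \ref{trunc}. By \eqref{bounds} and \eqref{datan}, the functions $A^n,b^n,c^n$ are bounded below by a positive constant on each set $[0,T]\times[d,\infty)$, uniformly in $n$. From now on, constants are independent of $n$. We omit the index $n$ in this section.

\subsection{Basic estimates}

\begin{lemma}[Integrability of the source on the half-line]\label{source}
For a.e.\ $t$ and every $T>0$,
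\begin{equation}\label{src}
\int_0^\infty\chi\Sigma_+\dd r\le C(\sigma),\qquad
\int_0^T\!\!\int_0^\infty\chi\Big(|\Sigma|+\frac br\tilde ZZ\Big)\dd r\dd t\le C(\sigma)(M^n+T).
\end{equation}
\end{lemma}

\begin{proof}
Write $\Sigma=\Sigma'-2\vartheta b\tilde ZZ/r$. Then $|\Sigma'|\le CbE/r$, so that $\int|\Sigma'|\dd r\le C$ by \eqref{bounds}. This gives the first estimate. Testing the equation for $J$ with functions of $t$ alone, we obtain, for a.e.\ $T$,
\[
\int_0^T\!\!\int\chi\Sigma\dd r\dd t=\int J(T,r)\dd r-\int J_0^n\dd r\ge-2M^n.
\]
The second estimate follows.
\end{proof}

Define $\Psi_1=\int_r^\infty U_1\dd y$ and $\Psi_2=\int_0^rU_2\dd y$. Both take values in $[0,2M^n]$. By \eqref{sys},
\[
\partial_t\Psi_1=\chi cF_1+B_1,\quad \partial_t\Psi_2=-\chi cF_2+B_2,\qquad
B_1=\int_r^\infty\chi\Sigma\dd y,\quad B_2=-\int_0^r\chi\Sigma\dd y.
\]
With $\mathcal B(t)=\int\chi|\Sigma|\dd r$, Lemma \ref{source} gives
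\begin{equation}\label{B}
|B_1|+|B_2|\le\mathcal B(t),\qquad \|\mathcal B\|_{L^1(0,T)}\le C,\qquad B_2\ge-C.
\end{equation}
Where $\chi=1$, the identities \eqref{dets} become
\begin{equation}\label{Psi}
\begin{aligned}
\eta_s\partial_t\Psi_1+cq_s\partial_r\Psi_1&=\gamma'c(\gamma-s)Zfe_s+B_1\eta_s,\\
\eta_s\partial_t\Psi_2+cq_s\partial_r\Psi_2&=\gamma'c(\gamma s-1)Zge_s+B_2\eta_s.
\end{aligned}
\end{equation}
For fixed $n$, the functions $\Psi_1,\Psi_2,m$ belong to $W^{1,\ell}((0,T)\times I_n)$, and $\eta_s,q_s,G_s$ belong to $L^\ell$, for all $\ell<\infty$. By density, a test function in \eqref{ent} may therefore be multiplied by any nonnegative smooth function of $(r,m,\Psi_1,\Psi_2)$.

\subsection{Higher integrability}

\begin{lemma}\label{high}
Let $T>0$ and $K\Subset\R_+$. For all large $n$ and all $s\in[\gamma^{-1},\gamma]$,
\begin{equation}\label{hi}
\int_0^T\!\!\int_KZe_s\big((\gamma-s)f+(\gamma s-1)g\big)\dd r\dd t\le C,
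\end{equation}
where $C$ is independent of $s$. In particular, taking $s=\gamma$, we find that $Z$ is bounded in $L^2_\loc$.
\end{lemma}

\begin{proof}
Denote the integrand by $X_s\ge0$. Choose $0\le\varphi\in C_c^1([0,\infty)\times\R_+)$ equal to $1$ on $[0,T]\times K$. For large $n$, we have $\chi=1$ and $c\ge c_*>0$ near $\operatorname{supp}\varphi$. There, \eqref{Gs} gives $|G_s|\le C_1(\eta_s+X_s)$, with $C_1$ independent of $s$.

Fix $N$ with $N\gamma'c_*\ge C_1+1$, and test \eqref{ent} with $\varphi e^{N(\Psi_1+\Psi_2)}$. The initial term is nonnegative and can be dropped. By \eqref{Psi},
\[
\iint e^{N(\Psi_1+\Psi_2)}\varphi X_s\le\iint e^{N(\Psi_1+\Psi_2)}\eta_s\big(|\varphi_t|+|\varphi_r|+C_1\varphi+N\mathcal B(t)\varphi\big).
\]
The exponential lies in $[1,e^{4NM^n}]$. The right side is bounded by \eqref{growth}, conservation of mass, and \eqref{B}.
\end{proof}

\begin{corollary}\label{equi}
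Fix $s\in(\gamma^{-1},\gamma)$. Then $\eta_s$ and $Z\eta_s$ are bounded in $L^\ell_\loc$ for some $\ell>1$. Moreover, $\partial_t\eta_s+\partial_r(cq_s)$ is bounded in the space of measures on each $\Omega\Subset\R_+^2$, for large $n$.
\end{corollary}

\begin{proof}
The bound on $\eta_s$ follows from \eqref{growth}, since $h<1$. Choose $\gamma^{-1}<s'<s<s''<\gamma$. The three monomials $Zg$, $Zge_{s'}$, $Zge_{s''}$ in $(f,g)$ are bounded in $L^1_\loc$, by Lemma \ref{high} and $Zg\le Z^2+E$.

The point $(s,1/s)$ lies in the interior of the triangle with vertices $0$, $(s',1/s')$, $(s'',1/s'')$. Also, $(\alpha,\beta)$ is an invertible linear function of $(s,1/s)$. Hence the exponent vector of $Zge_s$ is interior to the triangle spanned by those of the three monomials. So is the exponent vector of $(Zge_s)^\ell$, for $\ell>1$ close to $1$. The arithmetic-geometric mean inequality then bounds $(Zge_s)^\ell$ by a constant times the sum of the three monomials. The same argument applies to $Zfe_s$.

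By \eqref{Gs}, $G_s$ is now bounded in $L^1_\loc$. The distribution $\partial_t\eta_s+\partial_r(cq_s)-G_s$ is a nonnegative measure where $\chi=1$. Testing it with a cutoff function bounds its mass on $\Omega$.
\end{proof}

\section{Compensated Compactness Framework}

In this section we prove Theorem \ref{cc}. By the fundamental theorem on Young measures \cite{Ba}, a subsequence of $(U^j,c^j)$ generates probability measures $\hat\nu_{(t,r)}$ on $[0,\infty)^2\times[c_*,1]$. For a continuous function $\Phi$, denote its $\hat\nu$-integral by $\overline\Phi$. Then $\Phi(U^j,c^j)\rightharpoonup\overline\Phi$ in $L^1$ whenever this sequence is equi-integrable, and $\iint\overline\Phi\le\liminf\iint\Phi(U^j,c^j)$ whenever $\Phi\ge0$.

The coefficient $c^j$ may oscillate in time. For this reason we use the probability measure $\nu=\nu_{(t,r)}$ on $[0,\infty)^2$ defined by
\[
\langle\Phi\rangle=\int\Phi\dd\nu:=\overline{c\,\Phi(U)}\big/\,\overline c.
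\]
By assumption (i), for a.e.\ $(t,r)$,
\begin{equation}\label{mom}
\big\langle(1+f^2)(1+g^2)\big\rangle<\infty.
\end{equation}
Since $\alpha(1)=\beta(1)=\kappa/2$, we can fix an open interval $\mathcal I\ni1$ on which assumption (ii) holds and $0<\alpha,\beta<\frac12$. From \eqref{PQ},
\begin{equation}\label{wedge}
P_sQ_{s'}-P_{s'}Q_s=(\gamma^2-1)(s-s')fg\,e_se_{s'}.
\end{equation}

\begin{lemma}[Commutation relation]\label{comm}
For a.e.\ $(t,r)\in\Omega$ and all $s,s'\in\mathcal I$,
\begin{equation}\label{tartar}
\langle P_sQ_{s'}-P_{s'}Q_s\rangle=\langle P_s\rangle\langle Q_{s'}\rangle-\langle P_{s'}\rangle\langle Q_s\rangle.
\end{equation}
\end{lemma}

\begin{proof}
All exponents of $f$ and $g$ in $P_s$, $Q_s$, and \eqref{wedge} lie in $(0,2)$. By assumption (i), these functions of $U^j$ are bounded in $L^\ell(\Omega)$ for some $\ell\in(1,2]$. By assumption (ii), $\ba_s^j\rightharpoonup(\overline{\eta_s},\overline{cq_s})$ in $L^\ell$, and
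\[
\ba_s^j\wedge\ba_{s'}^j-c^j(\eta_sq_{s'}-\eta_{s'}q_s)(U^j)\to0\quad\text{in }L^1.
\]
Note that $\eta_sq_{s'}-\eta_{s'}q_s=-2(P_sQ_{s'}-P_{s'}Q_s)$. Lemma \ref{divcurl} therefore gives
\begin{equation}\label{t0}
\overline{c(\eta_sq_{s'}-\eta_{s'}q_s)}=\overline{\eta_s}\;\overline{cq_{s'}}-\overline{\eta_{s'}}\;\overline{cq_s}.
\end{equation}

We claim that $\overline{c\eta_s}=\overline c\;\overline{\eta_s}$; the argument is that of \cite[Lemma 5.1]{Li}. Let $a^j$ be the first component of $\ba_s^j$, let $\varphi\in C_c^1(\Omega)$, and let $\omega_\delta$ be an even mollifier in $r$. For fixed small $\delta$, the sequence $(\varphi a^j)*\omega_\delta$ is bounded in $BV(\Omega)$, so it converges strongly in $L^1$. Hence
\[
\iint\varphi a^j(c^j*\omega_\delta)\to\iint\varphi\,\overline{\eta_s}\,(\overline c*\omega_\delta).
\]
On $\operatorname{supp}\varphi$, the norm of $c^j-c^j*\omega_\delta$ in $L^{\ell/(\ell-1)}$ is at most $C\delta^{1-1/\ell}$, uniformly in $j$. Letting $\delta\to0$ proves the claim.

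Dividing \eqref{t0} by $\overline c$ now gives \eqref{tartar} a.e.\ for rational $s,s'$. The general case follows from \eqref{mom} and dominated convergence.
\end{proof}

\begin{theorem}[Reduction of the Young measure]\label{red}
Let $\nu$ be a probability measure on $[0,\infty)^2$ satisfying \eqref{mom} and \eqref{tartar}. Then either $\nu$ is supported on the axes, or it is a Dirac mass at a point of $(0,\infty)^2$.
\end{theorem}

\begin{proof}
Let $\nu_+$ be the finite measure $fg\,\nu$ on $(0,\infty)^2$. We may assume that its mass $|\nu_+|$ is positive. There are three steps.

1. \emph{A Pl\"ucker identity.} On $(0,\infty)^2$ we have $e_s=\exp(sw+z/s)$, where
\[
w=\frac{\gamma\ln f-\gamma^{-1}\ln g}{\gamma^2-\gamma^{-2}},\qquad z=\frac{\gamma\ln g-\gamma^{-1}\ln f}{\gamma^2-\gamma^{-2}}
\]
are the Riemann invariants. Put
\[
[s,s']:=(s-s')\int e_se_{s'}\dd\nu_+.
\]
By \eqref{wedge} and \eqref{tartar}, $(\gamma^2-1)[s,s']$ is the determinant of the planar vectors $(\langle P_s\rangle,\langle Q_s\rangle)$ and $(\langle P_{s'}\rangle,\langle Q_{s'}\rangle)$. The Pl\"ucker identity for four planar vectors gives, for $s_1,\dots,s_4\in\mathcal I$,
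\begin{equation}\label{pl}
[s_1,s_2][s_3,s_4]-[s_1,s_3][s_2,s_4]+[s_1,s_4][s_2,s_3]=0.
\end{equation}

2. \emph{Analytic continuation.} Let $\mathcal O$ be the connected component containing $1$ of the open set
\[
\{s\in\mathbb C\setminus\{0\}:\ |\mathrm{Re}\,\alpha(s)|<\tfrac12,\ |\mathrm{Re}\,\beta(s)|<\tfrac12\}.
\]
For $s,s'\in\mathcal O$, we have $fg|e_se_{s'}|\le(1+f^2)(1+g^2)$. By \eqref{mom}, $[s,s']$ is holomorphic on $\mathcal O^2$, and so \eqref{pl} holds on $\mathcal O^4$.

On the unit circle, $\mathrm{Re}\,\alpha=\mathrm{Re}\,\beta=\frac\kappa2\mathrm{Re}\,s$. On the imaginary axis, $\mathrm{Re}\,\alpha=\mathrm{Re}\,\beta=0$. Thus $\mathcal O$ contains the unit circle, and hence all of $i\R\setminus\{0\}$.

3. \emph{High frequencies.} Fix $\xi\in\R$. For large $N$, take $s_1=-s_2=i(N+\xi)$ and $s_3=-s_4=iN$. The middle product in \eqref{pl} is bounded by $\xi^2|\nu_+|^2$, so that
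\[
-4N(N+\xi)|\nu_+|^2+(2N+\xi)^2\Big|\int\exp\Big(i\xi w+\frac{i\xi z}{N(N+\xi)}\Big)\dd\nu_+\Big|^2=O(1).
\]
Divide by $4N^2$ and let $N\to\infty$. We obtain $|\int e^{i\xi w}\dd\nu_+|=|\nu_+|$ for all $\xi\in\R$, so $w$ is constant $\nu_+$-a.e.

Replacing each $s_i$ by $1/s_i$ exchanges $w$ and $z$, and multiplies all three products in \eqref{pl} by $(s_1s_2s_3s_4)^{-1}$. Hence $z$ is also constant. The restriction of $\nu$ to $(0,\infty)^2$ is therefore $a\delta_{U_*}$, for some $U_*$ and some $a\in(0,1]$. The functions $P_s,Q_s$ vanish on the axes, and \eqref{wedge} is nonzero at $U_*$ for $s\ne s'$. So \eqref{tartar} gives $a=a^2$, and $a=1$.
\end{proof}

Since $c_*\le c\le1$, the $U$-marginal of $\hat\nu_{(t,r)}$ has the same null sets as $\nu_{(t,r)}$. It therefore satisfies the same alternative. Let $U(t,r)=U_*$ in the Dirac case, and $U(t,r)=0$ otherwise. On $\{U\ne0\}$, we have $U^j\to U$ in measure, and a.e.\ along a subsequence. If $\Phi$ is continuous and vanishes on the axes, then $\min\{|\Phi(U^j)|,1\}\rightharpoonup0$ on $\{U=0\}$, so $\Phi(U^j)\to0$ in measure there. This proves Theorem \ref{cc}.

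\section{Existence of Global Finite-Mass Solutions of EEEs}

We now prove Theorem \ref{main} by letting $n\to\infty$ in the solutions $U^n$ of \S6. Subsequences are not relabelled. There are six steps.

\smallskip
1. \emph{Convergence of the entropies and the metric.} By \eqref{cr}, Lemma \ref{high}, and Corollary \ref{equi}, Theorem \ref{cc} applies on every rectangle $\Omega\Subset\R_+^2$, with $\ba_s^n=(\eta_s(U^n),c^nq_s(U^n))$. We obtain $U:\R_+^2\to\K$ with $U^n\to U$ a.e.\ on $\{U\ne0\}$. Below, fluid quantities without an index are evaluated at $U$. Convergence in measure and the bounds of \S6 give, for $s\in(\gamma^{-1},\gamma)$,
\begin{equation}\label{conv}
(Z^n,P_s^n,Q_s^n,Z^nP_s^n,Z^nQ_s^n)\to(Z,P_s,Q_s,ZP_s,ZQ_s)\qquad\text{in }L^1_\loc.
\end{equation}
The same holds with $\tilde Z^n$ in place of $Z^n$, because the measure of $\{Z^n>n\}$ tends to zero locally.

Since $|\partial_tm^n|+|\partial_rm^n|\le2E^n$, the sequence $m^n$ converges a.e.\ to some $m$. At this stage, $m$ is not known to equal $\int_0^rE\dd y$. Set $A=1-2m/r$. In the integral \eqref{cr} for $\ln c^n$, the integrand converges in $L^1_\loc$, and the contribution of $y\ge Y\ge1$ is at most $C/Y$ for $t\le T$. Hence $c^n\to c$ a.e., where $c$ satisfies \eqref{cr} with $\tilde Z=Z$, and $b^n\to b:=c/A$ a.e.

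The pointwise bounds in \eqref{bounds} pass to the limit. Define $\Sigma$ and $G_s$ by \eqref{Gam} and \eqref{Gs}, using these coefficients and $\tilde Z=Z$. As $E\le\liminf E^n$ a.e., Fatou's lemma gives, for a.e.\ $t$,
\begin{equation}\label{fatou}
\int_0^\infty E\dd r\le M,\qquad \int_0^\infty\frac{bE}{rA}\dd r\le1.
\end{equation}
It also gives \eqref{src} with $\chi=1$ and $M$ in place of $M^n$, and \eqref{hi}, for the limit. In particular, \eqref{rho2} holds. Finally, \eqref{Gs} and \eqref{conv} show that $G_s^n\to G_s$ in $L^1_\loc$. Hence $U$ satisfies \eqref{ent}, with $\chi=1$ and $I_n=\R_+$, for every $s\in(\gamma^{-1},\gamma)$.

\smallskip
2. \emph{The endpoint entropies.} We claim that, for the limit $U$,
\begin{equation}\label{endc}
(\eta_s,q_s,G_s,ZQ_s)\to(\eta_\gamma,q_\gamma,G_\gamma,ZQ_\gamma)\qquad\text{in }L^1_\loc\text{ as }s\uparrow\gamma.
\end{equation}
Since $U$ takes values in $\K$, the convergence of $\eta_s$, $q_s$, and $L_s$ follows from Lemma \ref{split}(v) and \eqref{growth}. For $s\in[1,\gamma]$, the point $(s,1/s)$ lies in the closed triangle with vertices $0$, $(1,1)$, $(\gamma,1/\gamma)$. Therefore
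\[
Zge_s\le Zg(1+e_1+e_\gamma)\in L^1_\loc,
\]
and $ZQ_s$ converges by dominated convergence. By \eqref{hi}, the remaining term $(\gamma-s)^2ZP_s$ in \eqref{Gs} is $O(\gamma-s)$ in $L^1_\loc$. This proves \eqref{endc}.

Exchanging $f$ and $g$ gives the convergence of $(\eta_s,q_s,G_s)$ as $s\downarrow\gamma^{-1}$. The initial entropies also converge, since $U_0$ takes values in $\K$. By \eqref{ends}, the functionals
\[
\mathcal L_i(\varphi):=-\iint\big(U_i\varphi_t+cF_i\varphi_r+(-1)^{i+1}\Sigma\varphi\big)-\int U_{0,i}\,\varphi(0,r)\dd r,\qquad i=1,2,
\]
are therefore nonnegative on nonnegative $\varphi\in C_c^1([0,\infty)\times\R_+)$.

\smallskip
3. \emph{No mass is lost.} Choose $\theta_j\in C_c^1(\R_+;[0,1])$ with $\theta_j=1$ on $[1/j,j]$ and $|\theta_j'|\le C/r$. By \eqref{fatou}, $cE/r\in L^1((0,T)\times\R_+)$. Since $|F_i|\le2E$,
\begin{equation}\label{flux}
\int_0^T\!\!\int_0^\infty c|F||\theta_j'|\dd r\dd t\to0\qquad\text{as }j\to\infty.
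\end{equation}
Let $\psi\in C_c^1([0,\infty))$ be nonincreasing, with $\psi(0)=1$. The sources cancel in $\mathcal L_1+\mathcal L_2$, so that
\[
0\le\lim_{j\to\infty}(\mathcal L_1+\mathcal L_2)(\psi\theta_j)=2\int_0^\infty|\psi'(t)|\Big(\int_0^\infty E\dd r-M\Big)\dd t\le0.
\]
Thus $\int_0^\infty E\dd r=M$ for a.e.\ $t$. Every nonnegative test function is at most $C\psi\theta_j$, for a suitable $\psi$ and all large $j$. Hence $\mathcal L_1=\mathcal L_2=0$. Applying this to $\varphi\theta_j$ with $\varphi\in C_c^1([0,\infty)^2)$, and using \eqref{flux} and \eqref{src}, we obtain \eqref{weak}.

On $(0,T)\times\R_+$, we have $(E-E^n)_+\to0$ in $L^1$ by dominated convergence. Also $\iint E^n=M^nT\to MT=\iint E$. Hence $E^n\to E$ in $L^1$. Since $0\le U_i^n\le2E^n$, and $U^n\to U$ a.e.\ on $\{U\neq0\}$,
\begin{equation}\label{strong}
U^n\to U\qquad\text{in }L^1((0,T)\times\R_+).
\end{equation}
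It follows that $m=\int_0^rE\dd y$, and that \eqref{met} holds with $n=\infty$. Equation \eqref{weak} gives $m_t=-cJ$. Define $\lambda,\mu$ by \eqref{lm}, and set
\[
\rho=\frac{fg}{2\pi(1+\sigma^2)r^2},\qquad v=\frac{f-g}{f+g},
\]
with $v=0$ where $U=0$. Since $U\in\K$, we have $|v|<1$, and \eqref{EJS} holds. This proves \eqref{bounds}, \eqref{ent}, and parts (i) and (iii) of Definition \ref{def}.

\smallskip
4. \emph{Convergence of the density in $L^2$.} Let $0\le\varphi\in C_c^1(\R_+^2)$. By \eqref{strong} and the equations for $J^n$ and $J$, we have $\iint\varphi\Sigma^n\to\iint\varphi\Sigma$. The part of $\Sigma^n$ that is linear in $Z^n$ converges in $L^1_\loc$. The other part is nonpositive and converges in measure. Scheff\'e's lemma thus gives $\Sigma^n\to\Sigma$, and so $G^n_\gamma\to G_\gamma$, in $L^1$ on compact subsets of $\R_+^2$.

This controls $\tilde Z^nZ^n$. To control $(Z^n)^2$, set
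\[
Y_s^n:=\gamma'(\gamma s-1)\iint\varphi\,c^n(Zge_s)(U^n),
\]
and define $Y_s$ in the same way for the limit. Fix $C_0\ge2\sup_nM^n$, and test \eqref{ent} with $\varphi(C_0-\Psi_2^n)$. By \eqref{Psi}, for large $n$,
\[
Y_s^n\ge\iint(C_0-\Psi_2^n)\big(\eta_s^n\varphi_t+c^nq_s^n\varphi_r+G_s^n\varphi\big)-\iint\varphi\,\eta_s^nB_2^n,
\]
with equality for $s=\gamma$. By \eqref{B},
\[
(\eta_s^n-\eta_\gamma^n)B_2^n\le(\eta_s^n-\eta_\gamma^n)_+\big(\mathcal B^n(t)+C\big)+C|\eta_s^n-\eta_\gamma^n|.
\]
Subtract the relations for $\gamma$ and $s$. Lemma \ref{split}(v), conservation of mass, and \eqref{B} yield
\[
Y_\gamma^n\le Y_s^n+C\iint_{\operatorname{supp}\varphi}\big(|\eta_\gamma^n-\eta_s^n|+|q_\gamma^n-q_s^n|+|G_\gamma^n-G_s^n|\big)+o(1),
\]
where $o(1)\to0$ as $s\uparrow\gamma$, uniformly in $n$.

Let $n\to\infty$, using \eqref{conv}, \eqref{strong}, and the convergence of $G^n_s$ and $G^n_\gamma$. Then let $s\uparrow\gamma$, using \eqref{endc}. We find $\limsup_nY_\gamma^n\le Y_\gamma$. Since $Zge_\gamma=Z^2/\kappa$ and $c^n$ is bounded below on $\operatorname{supp}\varphi$, the lemmas of Fatou and Scheff\'e give
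\begin{equation}\label{L2}
Z^n\to Z\qquad\text{in }L^2\text{ on compact subsets of }\R_+^2.
\end{equation}

\smallskip
5. \emph{The Einstein equations and the second law.} In the two displayed formulas of this step, all functions refer to $U^n$, on the interval where $\chi=1$. There $R=rA$ satisfies $R_t=2cJ$ and $R_r=1-2E$. Multiply the equation $J_t+(cS)_r=\Sigma$ by $1/R$ and use \eqref{alg}. The result is
\[
\Big(\frac JR\Big)_t+\Big(\frac{cS}R\Big)_r=\frac c{R^2}\Big(2\kappa'AZ-\frac{2m}rZ-S+2\vartheta Z(Z-\tilde Z)\Big).
\]
By \eqref{L2}, the last term tends to zero in $L^1$ on compact sets. By \eqref{strong}, the limit satisfies \eqref{ang}. Lemma \ref{einstein} now proves part (ii) of Definition \ref{def}.

Next, let $\omega=r^{1-\kappa}A^{-1/2}$. Then $(\ln\omega)_t=-bJ/r$ and $c(\ln\omega)_r=\frac br\big((1-\kappa)A+E-\frac mr\big)$. Multiplying the entropy inequality for $s=1$ by $\omega$ and using \eqref{G1}, we obtain
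\[
(\omega\eta_1)_t+(\omega cq_1)_r\ge\frac{\kappa'\omega b}r(\tilde Z-Z)q_1.
\]
The right side tends to zero in $L^1_\loc$ by Step 1, so $(\omega\eta_1)_t+(\omega cq_1)_r\ge0$ holds in the limit. Now $q_1=v\eta_1$ and $\eta_1=2(\gamma+1)(fg)^{(1+\kappa)/2}(1-v^2)^{-1/2}$, where $\frac{1+\kappa}2=\frac1{1+\sigma^2}$. This inequality is therefore \eqref{second}, and part (iv) of Definition \ref{def} is proved.

\smallskip
6. \emph{Continuity of the mass function.} Let $0\le\varphi\in C_c^1(\R_+)$. Compare the equality \eqref{ent} for $s=\gamma$ with the inequality for $s<\gamma$. For a.e.\ $t\le T$,
\[
\int\varphi(\eta_\gamma-\eta_s)(t,r)\dd r\le\int\varphi|\eta_\gamma-\eta_s|(U_0)\dd r+\int_0^T\!\!\int\big(|\varphi'||q_\gamma-q_s|+\varphi|G_\gamma-G_s|\big)\dd r\dd t.
\]
By \eqref{endc} and Lemma \ref{split}(v), $\varphi\eta_s\to\varphi\eta_\gamma$ in $L^\infty(0,T;L^1)$. Each $\eta_s$ with $s\in(\gamma^{-1},\gamma)$ belongs to $L^\infty(0,T;L^{1/h})$, where $1/h>1$. Hence the functions $U_1(t,\cdot)$ are locally equi-integrable, for $t$ in a subset of $[0,T]$ of full measure. The same holds for $U_2$.

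The functions $m(t,\cdot)$ are thus locally equicontinuous for these $t$. Since $\int|m_t|\dd r\le M$, the function $m$ has a continuous representative on $[0,\infty)\times\R_+$. So does $\lambda$, because $A\ge\underline A$. Theorem \ref{main} is proved.\hfill$\square$

\appendix
\section{A Div-Curl Lemma}

As in \cite{CDM}, the product in the following lemma is assumed to be equi-integrable. A sign condition replaces the uniform bounds in dual Lebesgue spaces. The blow-up argument is in the spirit of M\"uller's proof \cite{Mu} that $\mathrm{Det}=\det$.

\begin{lemma}\label{divcurl}
Let $\Omega\subset\R^2$ be bounded and open, and let $1<\ell\le2$. Let $\ba_j,\bb_j\in L^2(\Omega;\R^2)$ satisfy $a_j^0,b_j^0\ge0$, and suppose that $\dv\ba_j$ and $\dv\bb_j$ are bounded in the space of finite measures. If
\[
\ba_j\rightharpoonup\ba\ \text{ and }\ \bb_j\rightharpoonup\bb\ \text{ in }L^\ell(\Omega),\qquad \ba_j\wedge\bb_j\rightharpoonup D\ \text{ in }L^1(\Omega),
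\]
then $D=\ba\wedge\bb$ a.e.
\end{lemma}

\begin{proof}
The proof has two steps.

1. \emph{Blow-up.} The statement is local, and each field lies in $L^2$. Mollifying $\ba_j$ and $\bb_j$ at a sufficiently small scale depending on $j$, we may assume that they are smooth. Along a subsequence,
\[
|\ba_j|^\ell+|\bb_j|^\ell+|\dv\ba_j|+|\dv\bb_j|
\]
converges weakly-star to a finite measure $\varpi$. Let $\mathcal Q=(-2,2)^2$. Almost every $x_0\in\Omega$ is a Lebesgue point of $\ba,\bb,D$ and satisfies $\varpi(x_0+\delta\overline{\mathcal Q})=O(\delta^2)$. Fix such a point.

Take $\delta_i\to0$, and consider the fields $\ba_{j_i}(x_0+\delta_i\,\cdot)$ and $\bb_{j_i}(x_0+\delta_i\,\cdot)$ on $\mathcal Q$. If $j_i\to\infty$ fast enough, these fields, which we call $\ba_i,\bb_i$, satisfy
\begin{gather*}
\ba_i\rightharpoonup\ba(x_0),\quad \bb_i\rightharpoonup\bb(x_0)\ \text{ in }L^\ell(\mathcal Q),\qquad
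\ba_i\wedge\bb_i\to D(x_0)\ \text{ in }\mathcal D'(\mathcal Q),\\
\|\dv\ba_i\|_{L^1(\mathcal Q)}+\|\dv\bb_i\|_{L^1(\mathcal Q)}=O(\delta_i).
\end{gather*}

2. \emph{A bounded potential.} Let $\mathcal Q'=(-1,1)^2$, and let $0\le\phi\in C_c^1(\mathcal Q)$ equal $1$ on $\mathcal Q'$. Integrate $\dv(\phi\,\ba_i)$ and $\dv(\phi\,\bb_i)$ over $(-2,t)\times(-2,2)$. The sign condition gives
\begin{equation}\label{slice}
\sup_{|t|<1}\int_{-1}^1(a_i^0+b_i^0)(t,r)\dd r\le C.
\end{equation}
Fix $0\le\theta\in C_c^\infty(-1,1)$ with $\int\theta=1$, and define on $\mathcal Q'$
\[
\Psi_i(t,r)=\int\theta(y)\int_y^ra_i^0(t,r')\dd r'\dd y-\int_0^t\!\!\int\theta(y)a_i^1(t',y)\dd y\dd t'.
\]
Then $\partial_r\Psi_i=a_i^0$ and $\partial_t\Psi_i=-a_i^1+R_i$, where $|R_i(t,r)|\le\int_{-1}^1|\dv\ba_i|(t,y)\dd y$.

The sequence $\Psi_i$ is bounded in $W^{1,1}(\mathcal Q')$ and, by \eqref{slice}, in $L^\infty(\mathcal Q')$. A subsequence therefore converges in $L^{\ell/(\ell-1)}(\mathcal Q')$ to a function $\Psi$ with $(\partial_t\Psi,\partial_r\Psi)=(-a^1(x_0),a^0(x_0))$. For $\varphi\in C_c^\infty(\mathcal Q')$, integration by parts gives
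\[
\iint\varphi\,\ba_i\wedge\bb_i=-\iint\Psi_i\,\bb_i\cdot\nabla\varphi-\iint\varphi\Psi_i\dv\bb_i-\iint\varphi R_ib_i^0.
\]
The last two terms are $O(\delta_i)$, by the bound on $\Psi_i$ and \eqref{slice}. In the limit,
\[
D(x_0)\iint\varphi=-\iint\Psi\,\bb(x_0)\cdot\nabla\varphi=\ba(x_0)\wedge\bb(x_0)\iint\varphi.\qedhere
\]
\end{proof}

\end{document}
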